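\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{Low-lying eigenvalues of the SYK model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The SYK model with $n$ Majorana fermions has a spectrum of width of order $n$, and it is predicted to have exponentially many eigenvalues within distance of order $1/n$ from its ground state energy. We prove that for every $\ep>0$ and every sufficiently large fixed even interaction order $q$, almost surely for large $n$, at least $2^{(1-\ep)n/2}$ of the $2^{n/2}$ eigenvalues lie within $n^{-1+\ep}$ of the smallest one. In particular, the entropy is still extensive at temperature $n^{-2+2\ep}$. For every even $q\geq4$, we also find stretched exponentially many eigenvalues in a polynomially small window above the ground state.
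\end{abstract}
\maketitle

\section{Introduction}
The Sachdev-Ye-Kitaev (SYK) model grew out of a random quantum magnet \cite{SY} and was proposed by Kitaev \cite{K} as a model of a nearly extremal black hole. One of the main reasons for this interpretation is its \emph{residual entropy}. According to calculations in physics \cite{GPS,K,MS}, the entropy per fermion tends to a positive constant $S_0$ when first $n\to\infty$ and then the temperature tends to zero. This is not attributed to an exact degeneracy of the ground state. Rather, exponentially many levels are expected to accumulate immediately above it.

More precisely, in the normalization where the spectrum has width of order $n$, the density of eigenvalues at distance $x$ from the ground state energy is predicted to be proportional to
\begin{equation}\label{schw}
e^{nS_0}\sinh\sqrt{Cnx},\qquad S_0=\frac12\log2-\frac{\pi^2}{4q^2}+O(q^{-3}),
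\end{equation}
where $q$ is the interaction order \cite{Cot,MS,SW}. Feng, Tian and Wei \cite{FTW} proved the global law of the model and listed two problems about its edge. The first is to find the leading asymptotics of the extreme eigenvalue, and it has been solved by He \cite{He}. The second is to justify \eqref{schw} on the scale $x\sim1/n$.

This paper concerns the second problem. For large fixed $q$, we prove that there are exponentially many eigenvalues on almost this scale, with an exponential rate which is asymptotically sharp as $q\to\infty$.

\subsection{SYK model}
Let $n$ be even and let $q\geq4$ be an even integer which does not depend on $n$. Let $\psi_1,\dots,\psi_n$ be Majorana fermions, i.e., Hermitian matrices of size $2^{n/2}$ with $\{\psi_i,\psi_j\}=2\delta_{ij}$. For $S=\{i_1<\dots<i_r\}$ put $\Psi_S=\ii^{\lfloor r/2\rfloor}\psi_{i_1}\cdots\psi_{i_r}$, which is Hermitian and unitary. The Hamiltonian is
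\begin{equation}\label{syk}
H=H(J)=\sigma\sum_{|S|=q}J_S\Psi_S,\qquad \sigma^2=n\binom nq^{-1},
\end{equation}
where the real couplings $J_S$ are i.i.d. with a fixed law of mean $0$ and variance $1$. This is $\sqrt n$ times the matrix $H$ of \cite{FTW}, and up to a bounded factor it is the normalization used in physics. We write $\la_1(X)\leq\la_2(X)\leq\cdots$ for the eigenvalues of a Hermitian matrix $X$, and we study
$$\cN(x)=\#\{r:\ \la_r(H)\leq\la_1(H)+x\}.$$

\subsection{Exponentially many eigenvalues at the edge}
Our main result is the following.

\begin{thm}\label{main1}
There is an absolute constant $C_0$ with the following property. Let $0<\ep<1/2$, let $q\geq C_0\ep^{-2}\log(1/\ep)$ be a fixed even integer, and assume that the couplings have a finite eighth moment. Then
$$\cN(n^{-1+\ep})\geq2^{(1-\ep)n/2}$$
with probability $1-O(n^{-2})$, and hence almost surely for all large $n$.
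\end{thm}

Thus the mean level spacing in this window is exponentially small. The theorem also has a thermodynamic form. Let $\cS(X,T)$ be the von Neumann entropy of the Gibbs state $e^{-X/T}/\Tr e^{-X/T}$. Since
$$\cS(H,T)\geq\log\Tr e^{-(H-\la_1(H))/T}\geq\log\cN(x)-x/T,$$
Theorem \ref{main1} implies that almost surely
\begin{equation}\label{entropy}
\liminf_{n\to\infty}\frac1n\cS(H,T_n)\geq\frac{1-\ep}2\log2\qquad\text{whenever }T_n\geq n^{-2+2\ep}.
\end{equation}
So the residual entropy does not depend on taking $n\to\infty$ first. It is still present far below the temperature $1/n$, at which the large $n$ saddle point description is expected to break down.

\begin{rem}
For fixed $q$, the factor $1-\ep$ cannot be replaced by $1-o(1)$. Indeed, for Gaussian couplings we have $\E\Tr e^{-\beta H}\leq2^{n/2}e^{n\beta^2/2}$ by \cite{FTW}, and $\la_1(H)/n$ has a negative limit by \cite{He}. Hence $\cN(1)\leq2^{n/2}e^{-cn}$ for some $c=c(q)>0$ and all large $n$.
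\end{rem}

\begin{rem}
Bounds on the ground state energy were obtained in \cite{FTW,HO,ACKK,BKM}. The limit of the free energy was found at high temperature in \cite{GPSZ}. He \cite{He} identified it with the Schwinger-Dyson value at every fixed temperature and deduced the limit of $\la_1(H)/n$. These limits resolve energies up to $o(n)$. None of them changes if the smallest eigenvalue is lowered by $1$, so they give no lower bound on $\cN(x)$ for $x<1$. The local law of Benigni and Cipolloni \cite{BC} concerns the middle of the spectrum.
\end{rem}

\subsection{All interaction orders}
One step of the proof applies to every $q\geq4$ and gives the following result.

\begin{thm}\label{main2}
Let $q\geq4$ be even, let the couplings be standard Gaussian, and let $0\leq\gamma<(q-1)/12$. There is $c>0$ such that, almost surely for all large $n$,
$$\log\cN(n^{-\gamma})\geq c\,n^{\frac{q-1-12\gamma}{q+43}}.$$
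\end{thm}

In particular, the quartic model is gapless. When $q$ is large, Theorem \ref{main2} also reaches windows much smaller than $1/n$, with an exponent close to $1$.

\subsection{Further discussions}
The proof of Theorem \ref{main1} does not use the Schwinger-Dyson equations. It shows that each fermion contributes almost $\frac12\log2$ to the entropy, for one of two reasons.

The first reason is a strong response. We attach a new Majorana fermion, called a probe, to some $\psi_i$ whenever this lowers the free energy enough, and we repeat this along a sequence of decreasing couplings and temperatures. Using Stahl's theorem \cite{St}, we show that every probe attached in this way accounts for almost $\frac12\log2$ of the original entropy (Lemma \ref{probes}). When the procedure stops, all the $\psi_i$ have small matrix elements between low-energy states.

The second reason is symmetry. Conjugation by $\psi_i$ reverses the signs of the couplings containing $i$. We join $J$ to its image by a path of equally distributed couplings and transport the low-energy states along it. If products of fermions have very small matrix elements between these states, we obtain almost anticommuting unitaries which almost preserve the low-energy space. Then every fermion without a probe accounts for $\frac12\log2$ (Lemma \ref{symmetry}).

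To connect the two arguments we must pass from single fermions to products, which can join two low-energy states through high-energy ones. We suppress this effect by a weakly coupled bath (Lemma \ref{bath}). The energy cost of the bath is what limits the window to $n^{-1+\ep}$.

Several ingredients have a history. The second argument is of Lieb-Schultz-Mattis type \cite{LSM,Ha}; see \cite{KNS} for such arguments when a symmetry holds only in distribution. It uses the quasi-adiabatic continuation of Hastings and Wen \cite{HW} and its curvature, as in \cite{HM}. Dimension bounds for almost anticommuting operators appear in \cite{CRSV}. Auxiliary fermions of the same form as our bath are used by He \cite{He} to prove factorization at fixed temperature. A relation between slowly decaying correlations and residual entropy was argued in the mean-field approximation by Milekhin \cite{Mi}.

We do not prove all of \eqref{schw}. The following problems remain.

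1. For $q=4$, Theorem \ref{main2} gives only a stretched exponential bound. Is $\log\cN(1)$ of order $n$ for every even $q\geq4$?

2. For fixed $q$, does $n^{-1}\log\cN(n^{-1+\ep})$ converge to the predicted $S_0$, and can one obtain the hyperbolic sine in \eqref{schw}?

\section{Proof of Theorem \ref{main1}}
In this section we state three lemmas and deduce Theorem \ref{main1} from them. Their proofs are given in \S\ref{lemmas}. The couplings are standard Gaussian everywhere except in \S\ref{general}.

\subsection{Notations}
The constants $c,C>0$ may depend on $q$, $\ep$ and the law of the couplings, but not on $n$. All statements are for $n$ large enough. The operator, Hilbert-Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$, and $\tr$ is the trace divided by the dimension.

We will enlarge the system by further Majorana fermions, which anticommute with each other and with the $\psi_i$. We keep their total number even, adding an unused one if necessary, and we work in the irreducible representation. All Hamiltonians are linear combinations of monomials of even degree. An even monomial commutes with another monomial if they share an even number of fermions, and anticommutes with it otherwise.

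We regard the matrices as a Hilbert space with $\langle F,F'\rangle=\Tr F^*F'$. For every fermion $\gamma$, the map $F\mapsto\gamma F\gamma$ is a self-adjoint involution of this space. These maps commute, since they are diagonal in the basis of monomials. We set
$$\tau_i(F)=\psi_iF\psi_i,\qquad G=\frac1n\sum_{i=1}^n\tau_i,\qquad
\Phi_i(F)=\binom{n-1}{q-1}^{-1}\sum_{|S|=q,\ S\ni i}\Psi_SF\Psi_S .$$
Finally, let $H_i=\sigma\sum_{S\ni i}J_S\Psi_S$, and note that $\sigma^2\binom{n-1}{q-1}=q$.

\subsection{Some basic estimates on fermions}
The map $\binom{n-1}{q-1}\tau_i\Phi_i$ is the elementary symmetric polynomial of degree $q-1$ in the $\tau_l$, $l\neq i$. Their first power sum is bounded by $n|G|+1$, and their $j$-th power sum is bounded by $n\leq n^{j/2}$ for $j\geq2$. Newton's identities therefore give, in the sense of commuting operators,
\begin{equation}\label{newton}
|\Phi_i|\leq C\big(|G|+n^{-1/2}\big)^{q-1}.
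\end{equation}

Next, for every unit vector $v$ and $t\geq0$ we have
\begin{equation}\label{index}
\sum_{S\subseteq\{1,\dots,n\}}t^{|S|}\langle v,\Psi_Sv\rangle^2\leq\sqrt2\,(1+t^2)^{n/2}.
\end{equation}
Bounds of this kind are known \cite{HO,ACKK}; here is a short proof. The operator $\prod_i(1+\ii t\,\psi_i\otimes\psi_i)$ has norm $(1+t^2)^{n/2}$. In its expansion, the coefficient of $\Psi_S\otimes\Psi_S$ is $t^{|S|}$ for even $|S|$ and $\ii t^{|S|}$ for odd $|S|$. Taking the expectation in $v\otimes v$ gives \eqref{index}. With $t=n^{-1/2}$ and the Cauchy-Schwarz inequality, we get
\begin{equation}\label{lip}
\|H(J)-H(J')\|\leq\varrho\,|J-J'|,\qquad\varrho:=2\sigma n^{q/4}\leq Cn^{1/2-q/4},
\end{equation}
and the same bound for $H_i$. For any non-random Hermitian $R$ and any $r$, Gaussian concentration \cite{BLM} now gives
\begin{equation}\label{conc}
\PP\big(|\la_r(H+R)-\E\la_r(H+R)|\geq\varrho t\big)\leq2e^{-t^2/2}.
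\end{equation}

We also need the norm bounds
\begin{equation}\label{norms}
\PP\big(\|H\|\leq2n\ \text{ and }\ \max_i\|H_i\|\leq C\big)\geq1-e^{-n}.
\end{equation}
The first follows from \eqref{conc}, the symmetry $J\to-J$, and the bound $\E\la_{\max}(H)\leq n\sqrt{\log2}$ of \cite[Theorem 4]{FTW}. For the second we use creation and annihilation operators, as in \cite{BKM}. On vector-valued functions in the Gaussian $L^2$ space, let $a_S=\partial/\partial J_S$. Then $H_i=A+A^*$ with $A=\sigma\sum_{S\ni i}\Psi_Sa_S$, and
$$AA^*+A^*A=q+\sigma^2\sum_{S,S'\ni i}\{\Psi_S,\Psi_{S'}\}\,a_{S'}^*a_S .$$
The anticommutator vanishes if $S\cap S'=\{i\}$, so each $S$ has at most $Cn^{q-2}$ partners $S'$. For a polynomial $\phi$ of degree at most $n$ we have $\sum_S\|a_S\phi\|^2\leq n\|\phi\|^2$. Hence
$$\|A\phi\|^2+\|A^*\phi\|^2\leq(q+C\sigma^2n^{q-1})\|\phi\|^2\leq C\|\phi\|^2 .$$
It follows that $\E\Tr H_i^{2n}\leq2^{n/2}C^{2n}$, and Markov's inequality completes the proof of \eqref{norms}.

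\subsection{The bath and the probes}\label{param}
We now fix the parameters. Let
$$y=\log\frac{30}\ep,\qquad a=\frac\ep{10y},\qquad k=n^{\ep/4},\qquad\zeta=k^{-a/20}.$$
Then $k\geq\zeta^{-20}$. We choose $C_0$ so large that
\begin{equation}\label{largeq}
q\geq40\qquad\text{and}\qquad\zeta^{q-1}\leq n^{-35}.
\end{equation}
The strengths of the probes and the temperatures are
$$h_l=2^{-l}k^3n^{-2},\qquad T_l=(1-a)^lh_l,\qquad0\leq l\leq\ell,$$
where $\ell$ is the least integer such that $2(1+y)(1-a)^\ell\leq\zeta$. Put $h=h_\ell$. Since $(1-a)^{1/a}<1/2$, we have
\begin{equation}\label{hbounds}
c\,k^{-1/20}h_0\leq h\leq h_0,\qquad c\,\zeta h\leq(1+y)T_\ell\leq\zeta h/2,\qquad\zeta^4h\geq n^{-2}.
\end{equation}
The frequencies of the bath are defined by
$$\omega_j=k^{(L+1-j)/2}h,\qquad0\leq j\leq L+1,$$
where $L$ is the least integer such that $\omega_0\geq k/n$. Thus $1\leq L\leq C$ and $\omega_1<k/n$.

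For $1\leq i\leq n$ and $1\leq j\leq L$ we add two fermions $\gamma_{ij},\gamma'_{ij}$, and we define
$$b_{ij}=\frac{\gamma_{ij}+\ii\gamma'_{ij}}2,\qquad B_j=\sum_ib_{ij}^*b_{ij},\qquad X_j=\omega_j\sqrt{\frac kn}\,\sum_i\ii\psi_i\gamma_{ij}.$$
We have $\ii\psi_i\gamma_{ij}=\ii\psi_ib_{ij}+(\ii\psi_ib_{ij})^*$, so $\pm\ii\psi_i\gamma_{ij}\leq t+t^{-1}b_{ij}^*b_{ij}$ for all $t>0$. Taking $t=2\sqrt{k/n}$ gives
\begin{equation}\label{form}
\pm X_j\leq\omega_j(B_j/2+2k).
\end{equation}

A \emph{probe} $(i,t)$ at the site $i$ with strength $t$ is a term $\ii t\psi_i\eta$, where $\eta$ is a new fermion which occurs in no other term. For a finite list $K$ of probes, with repetitions allowed, let
$$\cH_K=H+\sum_{j=1}^L(\omega_jB_j+X_j)+\text{(the sum of the probes in $K$)}.$$
We write $|K|$ for the length of $K$ and $K+M$ for the concatenation of two lists.

\subsection{Three lemmas}
The first two lemmas are deterministic.

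\begin{lem}\label{probes}
For every $J$ there is a list $K$ of probes with strengths in $\{h_0,\dots,h_\ell\}$ such that
\begin{equation}\label{noresponse}
\la_1(\cH_{K+(i,h)})\geq\la_1(\cH_K)-\zeta h/2\qquad\text{for all }1\leq i\leq n,
\end{equation}
and, for every $r$,
\begin{equation}\label{account}
\cS(\cH_\emptyset,T_0)\geq\Big(1-\frac\ep2\Big)\frac{|K|}2\log2+\log r-\frac{\la_r(\cH_K)-\la_1(\cH_K)}{T_\ell}-1 .
\end{equation}
\end{lem}

\begin{lem}\label{bath}
Let $\|H\|\leq3n$, and let $K$ be a list of at most $n\log n$ probes with strengths in $\{h_0,\dots,h_\ell\}$. Assume that $\la_1(\cH_{K+(i,h)})\geq\la_1(\cH_K)-\zeta h$ for all $i$. Then every spectral projection $P=\mathbf 1(\cH_K\leq E)$ with $E\leq\la_1(\cH_K)+\zeta^4h$ satisfies
$$\|\Phi_i(P)\|_2\leq C\zeta^{q-1}\|P\|_2\qquad\text{for all }1\leq i\leq n.$$
\end{lem}

The third lemma holds for every even $q\geq4$ and does not involve the parameters of \S\ref{param}. We say that a property of $J$ holds \emph{stably} if there is a set of Gaussian measure at least $3/4$ such that the property holds at all points within Euclidean distance $\log n$ of this set.

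\begin{lem}\label{symmetry}
Let $\cH=H+R$, where $R$ is a non-random Hamiltonian of an enlarged system. Let $U\subseteq\{1,\dots,n\}$ have even cardinality $m\geq2$. Suppose that there are pairwise anticommuting unitaries $W_i$, $i\in U$, which commute with $R$ and satisfy $W_i\Psi_SW_i^*=(-1)^{\mathbf 1(i\in S)}\Psi_S$ for $|S|=q$. Let $x,\vartheta\in(0,1]$ satisfy
\begin{equation}\label{small}
m^{11}\sqrt\vartheta\leq c_0x^3,\qquad x/m\geq\varrho(\log n)^2,
\end{equation}
where $c_0>0$ is a sufficiently small constant depending only on $q$. Assume that the following holds stably: every projection $P=\mathbf 1(\cH\leq E)$ with $E\leq\la_1(\cH)+x$ and $\rank P\leq2^m$ satisfies $\|\Phi_i(P)\|_2\leq\vartheta\|P\|_2$ for all $i\in U$. Then
$$\E\la_{2^{m/2-1}}(\cH)-\E\la_1(\cH)\leq x .$$
\end{lem}

\subsection{Gaussian couplings}
Let $\Omega$ be the event that $\|H\|\leq2n$ and
$$|\la_r(\cH_K)-\E\la_r(\cH_K)|\leq n^{-4}$$
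for all $r$ and all lists $K$ of at most $n\log n+1$ probes with strengths in $\{h_0,\dots,h_\ell\}$. There are at most $\exp(Cn\log^2n)$ such pairs $(K,r)$, and $\varrho\leq n^{-9}$ by \eqref{largeq}. So \eqref{conc} and \eqref{norms} give $\PP(\Omega)\geq1-2e^{-n}$.

Fix $J^0\in\Omega$, and let $K$ be the list which Lemma \ref{probes} gives for $J^0$. From now on $K$ is a fixed non-random list. Since $\cH_\emptyset$ has size $2^{n/2+nL}$, the bound \eqref{account} with $r=1$ shows that $|K|\leq Cn$. Let $J$ be within distance $\log n$ of $\Omega$. By \eqref{lip}, the eigenvalues of $\cH_K$ and $\cH_{K+(i,h)}$ at $J$ differ from those at $J^0$ by at most $3n^{-4}$. As $\zeta h\geq n^{-2}$, it follows from \eqref{noresponse} that the assumptions of Lemma \ref{bath} hold at $J$. Its conclusion therefore holds stably.

Let $U$ be the set of sites which carry no probe of $K$, with one site removed if this is needed to make $m=|U|$ even. Then $m\geq n-|K|-1$. For $i\in U$ put
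$$W_i=\psi_i\prod_{j=1}^L(\ii\gamma_{ij}\gamma'_{ij}).$$
These are odd monomials in disjoint sets of fermions, so they anticommute. Each $W_i$ shares zero or two fermions with every monomial of $R=\cH_K-H$, so it commutes with $R$. It anticommutes with $\Psi_S$, $|S|=q$, exactly when $i\in S$. By \eqref{largeq} and \eqref{hbounds}, the conditions \eqref{small} hold with $x=\zeta^4h$ and $\vartheta=C\zeta^{q-1}$.

If $m\geq2$, Lemma \ref{symmetry} and the definition of $\Omega$ give $\la_r(\cH_K)-\la_1(\cH_K)\leq2x\leq T_\ell$ at $J^0$, where $r=2^{m/2-1}$. If $m=0$, we take $r=1$. In both cases \eqref{account} and $|K|+m\geq n-1$ yield
\begin{equation}\label{total}
\cS(\cH_\emptyset,T_0)\geq\Big(1-\frac\ep2\Big)\frac n2\log2-C\qquad\text{on }\Omega.
\end{equation}

It remains to remove the bath. Let $T_*=T_0\log n$ and
$$\Lambda=\log\Tr e^{-(H-\la_1(H))/T_*},$$
where the trace is in the original dimension $2^{n/2}$. The function $f(T)=T\log\Tr e^{-\cH_\emptyset/T}$ is convex, with derivative $\cS(\cH_\emptyset,T)$. A ground state of $H$ annihilated by all the $b_{ij}$ is a trial state for $\cH_\emptyset$, so $f(T_0)\geq-\la_1(\cH_\emptyset)\geq-\la_1(H)$. On the other hand, $\cH_\emptyset\geq H+\sum_j\omega_j(B_j/2-2k)$ by \eqref{form}, and hence
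$$f(T_*)\leq-\la_1(H)+T_*\Lambda+2Lk\omega_1+T_*nL\,e^{-\omega_L/(2T_*)}.$$
The last two terms are $o(nT_*)$, because $k\omega_1/T_0\leq n/k$ and $\omega_L\geq ck^{9/20}T_0$. By convexity,
$$\cS(\cH_\emptyset,T_0)\leq\frac{f(T_*)-f(T_0)}{T_*-T_0}\leq\Lambda+o(n).$$
Together with \eqref{total}, this gives
\begin{equation}\label{Lambda}
\Lambda\geq\Big(1-\frac{2\ep}3\Big)\frac n2\log2\qquad\text{on }\Omega .
\end{equation}
Finally, $nT_*\leq n^{-1+\ep}$, so for every $J$
\begin{equation}\label{count}
e^\Lambda\leq\cN(nT_*)+2^{n/2}e^{-n}\leq2\,\cN(n^{-1+\ep}).
\end{equation}
This proves Theorem \ref{main1} for Gaussian couplings.

\subsection{General couplings}\label{general}
Let $f_T(J)=T\log\Tr e^{-H(J)/T}$ and $\tilde\Lambda=(f_{T_*}-f_{T_*/n})/T_*$. Then $|\tilde\Lambda-\Lambda|\leq1$, and $T_*\geq n^{-2}$. Duhamel's formula and H\"older's inequality give $|\partial^3f_T/\partial J_S^3|\leq6\sigma^3T^{-2}$. We replace the couplings by Gaussian ones, one at a time, and use Taylor's formula. This changes $\E\tilde\Lambda$ by at most $Cn^8\sigma^3\binom nq=Cn^9\sigma=o(1)$.

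The function $f_T$ is convex in $J$, and it is $\varrho$-Lipschitz by \eqref{lip}. If $J'$ is an independent copy of $J$, the Efron-Stein inequality \cite{BLM} gives
$$\operatorname{var}f_T\leq\E\sum_S\Big(\frac{\partial f_T}{\partial J_S}\Big)^2(J_S-J'_S)^2\leq\varrho^2\,\E\max_S(J_S-J'_S)^2\leq Cn^{1-q/4},$$
where we used the eighth moment. So $\operatorname{var}\tilde\Lambda\leq1$. By \eqref{Lambda} and Chebyshev's inequality, $\Lambda\geq(1-3\ep/4)\frac n2\log2$ with probability $1-O(n^{-2})$. Now \eqref{count} and the Borel-Cantelli lemma complete the proof of Theorem \ref{main1}.

\section{Proof of Theorem \ref{main2}}
Here we need neither the bath nor the probes, because $G$ is small on every projection of small rank. Let $P=\sum_{j=1}^rv_jv_j^*$ with orthonormal $v_j$. For real $s$, the operator $e^{snG}=\prod_i(\cosh s+\tau_i\sinh s)$ is positive. The Cauchy-Schwarz inequality and \eqref{index} give
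\begin{align*}
\frac{\langle P,e^{snG}P\rangle}{\|P\|_2^2}&\leq\sum_j\langle v_jv_j^*,e^{snG}(v_jv_j^*)\rangle\\
&=(\cosh s)^n\sum_j\sum_S(\tanh s)^{|S|}\langle v_j,\Psi_Sv_j\rangle^2\leq\sqrt2\,r\,e^{ns^2}.
\end{align*}
Thus the spectral measure of $G$ in the vector $P/\|P\|_2$ gives mass at most $3re^{-nt^2/4}$ to $\{|G|\geq t\}$. If $r\leq2^m$, then \eqref{newton} implies
$$\|\Phi_i(P)\|_2\leq\vartheta\|P\|_2,\qquad\vartheta=C(m/n)^{(q-1)/2}.$$

We apply Lemma \ref{symmetry} with $R=0$, $W_i=\psi_i$ and $x=n^{-\gamma}/2$. Let $m$ be the largest even integer below $c\,n^{(q-1-12\gamma)/(q+43)}$. If $c$ is small, the first condition in \eqref{small} holds. It implies $x/m\geq cn^{-(q-1)/12}\geq cn^{1/4}\varrho$, so the second one holds too. Therefore $\E\la_{2^{m/2-1}}(H)-\E\la_1(H)\leq x$. By \eqref{conc}, we have $\cN(n^{-\gamma})\geq2^{m/2-1}$ with probability at least $1-4e^{-c\sqrt n}$, and Theorem \ref{main2} follows.

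\section{Proof of lemmas}\label{lemmas}

\subsection{Proof of Lemma \ref{probes}}
Let
$$g_T(K)=T\log\tr e^{-\cH_K/T},\qquad g_0(K)=-\la_1(\cH_K).$$
This is a continuous convex function of $T\geq0$, and it is not affected by unused fermions. A list $M$ of probes with strengths at most $h_0$ has total norm at most $h_0\sqrt{n|M|}$, because probes at the same site anticommute. Hence all the maxima below are attained.

\subsubsection{Halving the strength of one probe}
Stahl's theorem \cite{St}, formerly the Bessis-Moussa-Villani conjecture, says that for Hermitian matrices $X,Y$ there is a positive compactly supported measure $\mu$ on $\mathbb R$ with $\Tr e^{X+tY}=\int e^{ts}\mu(ds)$ for all real $t$. It is usually stated for semidefinite $Y$, and the general case follows by adding a constant to $Y$.

Fix $K$, $i$ and $T>0$. Conjugation by the fermion of the probe $(i,t)$ changes $t$ to $-t$ and preserves $\cH_K$. So there is a probability measure $\mu$ such that
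$$\exp\Big(\frac{g_T(K+(i,t))-g_T(K)}T\Big)=\int\cosh(ts)\,\mu(ds)=:\cosh u(t),\qquad u(t)\geq0 .$$
Since $\cosh(z/2)=\sqrt{(1+\cosh z)/2}$ is a concave function of $\cosh z$, Jensen's inequality gives
\begin{equation}\label{half}
u(t)\geq2u(t/2).
\end{equation}

\subsubsection{Halving the strength of many probes}
We call $K$ \emph{$l$-saturated} if
$$g_{T_l}(K+M)-g_{T_l}(K)\leq|M|\,T_l\log\cosh y$$
for every list $M$ of probes of strength $h_l$. We claim that in this case
\begin{equation}\label{weak}
g_{T_l}(K+M)-g_{T_l}(K)\leq|M|\,T_l\log\cosh(y/2)
\end{equation}
for every list $M$ of probes of strength $h_l/2$.

To see this, consider lists $M$ with $m_1$ probes of strength $h_l$ and $m_2$ probes of strength $h_l/2$, where $m_1,m_2\geq0$ are arbitrary. Among the maximizers of
$$T_l^{-1}g_{T_l}(K+M)-m_1\log\cosh y-m_2\log\cosh(y/2),$$
choose one with the least $m_2$. Suppose that it contains a probe $(i,h_l/2)$, and define $u$ with respect to all the other probes of $K+M$. Removing this probe cannot increase the functional, so $u(h_l/2)\geq y/2$. By \eqref{half}, doubling its strength increases the functional by at least
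$$\phi\big(2u(h_l/2)\big)-\phi(y),\qquad\text{where }\phi(z)=\log\cosh z-\log\cosh(z/2).$$
This is nonnegative, since $\phi$ is increasing on $[0,\infty)$. We have found a maximizer with smaller $m_2$, which is a contradiction. Hence $m_2=0$. By saturation the empty list is then also a maximizer, and \eqref{weak} follows.

\subsubsection{Construction of $K$}
The list $K_0=\emptyset$ is $0$-saturated, because $h_0=T_0$ and $\log\cosh y\geq1$. Given an $l$-saturated list $K_l$ with $l<\ell$, let $K_{l+1}=K_l+M$, where $M$ maximizes
$$g_{T_{l+1}}(K_l+M)-|M|\,T_{l+1}\log\cosh y$$
over the lists of strength $h_{l+1}$. Then $K_{l+1}$ is $(l+1)$-saturated, and
\begin{equation}\label{gain}
g_{T_{l+1}}(K_{l+1})-g_{T_{l+1}}(K_l)\geq|M|\,T_{l+1}\log\cosh y .
\end{equation}
Write $\kappa=T_{l+1}/T_l=(1-a)/2$ and $c_*=(1-\ep/4)\log2$. By the choice of $y$ and $a$,
$$\kappa\log\cosh y-\log\cosh\frac y2\geq(1-\kappa)\log2-\frac{ay}2-e^{-y}\geq(1-\kappa)c_* .$$
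Let $s_l$ be the derivative of $T\mapsto g_T(K_l)$ at $T_l$. Convexity, \eqref{weak} and \eqref{gain} give
$$s_l\geq\frac{g_{T_l}(K_l)-g_{T_{l+1}}(K_l)}{T_l-T_{l+1}}\geq\frac{g_{T_l}(K_{l+1})-g_{T_{l+1}}(K_{l+1})}{T_l-T_{l+1}}+c_*|M|\geq s_{l+1}+c_*|M| .$$
Summing over $l$, we obtain $s_0\geq s_\ell+c_*|K_\ell|$.

In the last step let $K=K_\ell+M$, where $M$ maximizes $g_0(K_\ell+M)-|M|\zeta h/2$ over the lists of strength $h$. Maximality gives \eqref{noresponse}. Together with \eqref{hbounds}, it also gives $g_0(K)-g_0(K_\ell)\geq|M|(1+y)T_\ell$. Saturation gives $g_{T_\ell}(K)-g_{T_\ell}(K_\ell)\leq|M|yT_\ell$. If $d_K$ denotes the size of $\cH_K$, then for every $r$
\begin{align*}
s_\ell&\geq\frac{g_{T_\ell}(K_\ell)-g_0(K_\ell)}{T_\ell}\geq|M|+\frac{g_{T_\ell}(K)-g_0(K)}{T_\ell}\\
&\geq c_*|M|+\log\frac r{d_K}-\frac{\la_r(\cH_K)-\la_1(\cH_K)}{T_\ell}.
\end{align*}
Since $\cS(\cH_\emptyset,T_0)=s_0+\log d_\emptyset$ and $d_K=2^{\lceil|K|/2\rceil}d_\emptyset$, this proves \eqref{account}.\qed

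\subsection{Proof of Lemma \ref{bath}}
Write $\cH=\cH_K-\la_1(\cH_K)\geq0$ and $P_w=\mathbf 1(\cH\leq w)$. The assumption says that $\cH+\ii h\psi_i\eta\geq-\zeta h$, where the new fermion $\eta$ commutes with $\cH$. Conjugation by $\eta$ gives the same inequality with $-\psi_i$ in place of $\psi_i$. Compressing both inequalities by $P_{\zeta h}$, we get
\begin{equation}\label{PpsiP}
\|P_{\zeta h}\psi_iP_{\zeta h}\|\leq2\zeta\qquad\text{for all }i.
\end{equation}

\subsubsection{A decomposition of $G$}
On the Hilbert space of matrices we define, for $1\leq j\leq L$,
$$\cE(F)=\cH F+F\cH,\qquad\cB_j(F)=B_jF+FB_j,$$
$$Y_j(F)=\frac1{4k}\sum_i\big(\gamma'_{ij}F\gamma'_{ij}-\gamma_{ij}F\gamma_{ij}\big)=-\frac1{2k}\sum_i\big(b_{ij}Fb_{ij}+b_{ij}^*Fb_{ij}^*\big).$$
We also set $Y_0=G$ and $Y_{L+1}=\cB_0=\cB_{L+1}=0$. These operators are self-adjoint, and $\cE,\cB_j\geq0$.

All the $Y_j$ and $\cB_l$ commute. The only case to check is $l=j$. We have $b_{ij}^*b_{ij}=(1+\ii\gamma_{ij}\gamma'_{ij})/2$. The anticommutator with $\ii\gamma_{ij}\gamma'_{ij}$ annihilates a monomial which contains exactly one of these two fermions. It maps the other monomials among themselves, up to scalars, and on them the $i$-th term of $Y_j$ vanishes.

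For $0\leq j\leq L$, let
$$D_j=Y_j-Y_{j+1},\qquad Q_j=1+(\cB_j+\cB_{j+1})/k,\qquad\text{so that}\quad G=\sum_{j=0}^LD_j .$$
We claim that
\begin{equation}\label{DQ}
\pm D_j\leq Q_j\leq C(1+\cE/\omega_{j+1}).
\end{equation}
The inequality $|\Tr F^*bFb|\leq\|bF\|_2\|bF^*\|_2$ gives $\pm Y_j\leq\cB_j/(2k)$ for $j\geq1$, and $\pm G\leq1$. This proves the first inequality. For $1\leq j\leq L$, the operator $\cH-\omega_jB_j-X_j$ commutes with all the $b_{ij}$, $1\leq i\leq n$, so it has a ground state annihilated by them. In this state $B_j$ and $X_j$ have expectation zero, and hence $\cH-\omega_jB_j-X_j\geq0$. By \eqref{form} we get $B_j\leq4k+2\cH/\omega_j$, which proves the second inequality.

\subsubsection{The mean of $D_j$ at low energy}
Fix $j$ and write $D=D_j$, $Q=Q_j$ and $\omega=\omega_{j+1}$. We show that there is a constant $C_1$ such that
\begin{equation}\label{mean}
\langle F,\cE F\rangle\leq\zeta^3\omega\|F\|_2^2\quad\Longrightarrow\quad|\langle F,DF\rangle|\leq C_1\zeta\|F\|_2^2 .
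\end{equation}
Let $\|F\|_2=1$, $P=P_{\zeta\omega}$, $F_1=PFP$ and $F_2=F-F_1$. This orthogonal decomposition commutes with $\cE$, and $\cE\geq\zeta\omega$ on its second part. So $\|F_2\|_2^2\leq\zeta^2$. By \eqref{DQ} we have $\langle F_1,QF_1\rangle\leq C$ and $\langle F_2,QF_2\rangle\leq C\zeta^2$, and therefore
$$|\langle F,DF\rangle-\langle F_1,DF_1\rangle|\leq C\zeta .$$

Let $l\in\{j,j+1\}$ with $1\leq l\leq L$. The anticommutation relations give
$$[\cH,b_{il}]=-\omega_l\big(b_{il}-\ii\sqrt{k/n}\,\psi_i\big).$$
We also have $\|[\cH,Pb_{il}P]\|\leq\zeta\omega\|Pb_{il}P\|$ and $\omega\leq\omega_l$. It follows first that $\|Pb_{il}P\|\leq2\sqrt{k/n}$, and then that
$$\big\|Pb_{il}P-\ii\sqrt{k/n}\,P\psi_iP\big\|\leq2\zeta\sqrt{k/n}.$$
Inserting this in the second formula for $Y_l$, we get $|\langle F_1,(Y_l-G)F_1\rangle|\leq C\zeta$. This proves \eqref{mean} for $j<L$. For $j=L$ we have $\omega=h$, and we use in addition that $|\langle F_1,GF_1\rangle|\leq4\zeta^2$ by \eqref{PpsiP}.

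\subsubsection{The tail of $D_j$ at low energy}
We next use the IMS localization formula (see \cite{CFKS}) to turn \eqref{mean} into a tail bound. Let $\Pi=\mathbf 1(\cE\leq2\zeta^4h)$, $\Delta=\zeta(\log n)^{-2}$, and
$$\alpha(t)=\big\|Q^{1/2}\,\mathbf 1(D\geq t)\,\Pi\big\|,$$
where the norm is the operator norm on the Hilbert space of matrices. The function $\alpha$ is nonincreasing, and $\alpha\leq C$ by \eqref{DQ}. We claim that
\begin{equation}\label{halving}
\alpha(t+\Delta)\leq\tfrac12\alpha(t-\Delta)\qquad\text{for }t>C_1\zeta .
\end{equation}

Suppose that this fails for some $t$. Let $F$ be a unit vector in the range of $\Pi$ at which the norm $\alpha(t+\Delta)$ is attained. Let $f$ be the continuous function which is $0$ below $t$, is $1$ above $t+\Delta$, and is linear in between. Put $F'=f(D)F$. Then
\begin{equation}\label{lower}
\langle F',QF'\rangle\geq\alpha(t+\Delta)^2>\tfrac14\alpha(t-\Delta)^2 .
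\end{equation}
Decompose $F=\sum_uF_u$ according to the joint eigenvalues $u$ of $(Y_j,Y_{j+1})$, and let $f_u$ be the corresponding value of $f(D)$. We have the identity
\begin{equation}\label{ims}
\langle F',\cE F'\rangle=\operatorname{Re}\langle f(D)F,f(D)\cE F\rangle-\frac12\sum_{u,v}(f_u-f_v)^2\langle F_u,\cE F_v\rangle .
\end{equation}
The vector $\cE F$ lies in the range of $\Pi$, and $Q\geq1$. So the first term is at most $2\zeta^4h\,\alpha(t-\Delta)^2$.

Only the parts of $\cE$ which do not commute with $D$ contribute to the second term. The operators $nG$ and $4kY_l$, $l\geq1$, have integer eigenvalues, and multiplication on either side by a monomial of $\cH$ changes them by at most $2q$. So each $u$ is connected to at most $C$ values of $v$. There are two kinds of contributions.
\begin{itemize}
\item Those of $X_l$, where $l\in\{j,j+1\}$ and $1\leq l\leq L$. They change $D$ by at most $3/k$. By \eqref{form}, the map $F\mapsto X_lF+FX_l$ lies between $-4k\omega_jQ$ and $4k\omega_jQ$. So its matrix element between $F_u$ and $F_v$ is at most $4k\omega_j\|Q^{1/2}F_u\|_2\|Q^{1/2}F_v\|_2$ in modulus.
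\item When $j=0$, also those of $H$, the probes, and the $X_l$ with $l\geq2$. They have total norm at most $Cn$, and they change $D$ by at most $2q/n$. Recall that $1/n\leq\omega_0/k$.
\end{itemize}
All these changes of $D$ are smaller than $\Delta$. Hence a pair $(u,v)$ contributes only if $D\geq t-\Delta$ at both $u$ and $v$. Since $Q$ commutes with $Y_j$ and $Y_{j+1}$, the second term in \eqref{ims} is bounded by
$$\frac{C\omega_j}{k\Delta^2}\,\alpha(t-\Delta)^2=\frac{C\omega(\log n)^4}{\sqrt k\,\zeta^2}\,\alpha(t-\Delta)^2\leq\zeta^4\omega\,\alpha(t-\Delta)^2 .$$
Using $h\leq\omega$, \eqref{lower} and \eqref{DQ}, we obtain
$$\langle F',\cE F'\rangle\leq12\,\zeta^4\omega\langle F',QF'\rangle\leq C\zeta^4\big(\omega\|F'\|_2^2+\langle F',\cE F'\rangle\big).$$
Thus $F'\neq0$ satisfies the assumption of \eqref{mean}. But $\langle F',DF'\rangle\geq t\|F'\|_2^2$ with $t>C_1\zeta$. This contradiction proves \eqref{halving}.

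Iterating \eqref{halving} gives $\alpha((C_1+1)\zeta)\leq C\,2^{-(\log n)^2/2}$. The same argument applies to $-D$. Since $G$ is the sum of the commuting operators $D_0,\dots,D_L$, we conclude that
$$\big\|\mathbf 1(|G|>C\zeta)\,\Pi\big\|\leq n^{-q}.$$
The projections in the statement of Lemma \ref{bath} belong to the range of $\Pi$. As $\zeta\geq n^{-1/2}$, the lemma now follows from \eqref{newton}.\qed

\subsection{Proof of Lemma \ref{symmetry}}
We begin with a dimension bound for unitaries which almost anticommute on one matrix.

\begin{lem}\label{dimension}
Let $m$ be even, let $\Gamma_1,\dots,\Gamma_m$ be unitaries, and let $P$ be an orthogonal projection. Suppose that $\xi=P\xi P$, $\|\xi\|_2=1$, and
$$\|[\Gamma_i,\xi]\|_2\leq\delta,\qquad\|\{\Gamma_i,\Gamma_j\}\xi\|_2\leq\delta\quad(i\neq j),$$
where $\delta\leq1/(4m^3)$. Then $\rank P\geq2^{m/2-1}$.
\end{lem}

\begin{proof}
For $S\subseteq\{1,\dots,m\}$, let $\Gamma_S$ be the ordered product of the $\Gamma_i$, $i\in S$. Put $\xi_S=\Gamma_S\xi$ and $e_i(S)=(-1)^{|S\setminus\{i\}|}$. Since $m$ is even, the map $S\mapsto(e_i(S))_i$ is a bijection onto $\{\pm1\}^m$.

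We have $\|[\Gamma_S,\xi]\|_2\leq|S|\delta$. Hence $\|P\xi_SP-\xi_S\|_2\leq m\delta$, and $\|\{\Gamma_i,\Gamma_j\}\Gamma_{S'}\xi\|_2\leq2m\delta$ whenever $i\neq j$ and $|S'|<m$. Moving $\Gamma_i$ through the factors of $\Gamma_S$ and then through $\xi$, we get
$$\|\Gamma_i\xi_S\Gamma_i^*-e_i(S)\xi_S\|_2\leq2m^2\delta .$$
Let $\mathrm{Ad}_i(F)=\Gamma_iF\Gamma_i^*$, and let $M_S$ be the ordered product of the contractions $(1+e_i(S)\mathrm{Ad}_i)/2$. Then $\|M_S\xi_S-\xi_S\|_2\leq m^3\delta$, so $\|M_S(P\xi_SP)\|_2\geq1/2$. Therefore the compression of $M_S^*M_S$ to the space $\{F:F=PFP\}$ has trace at least $1/4$. The parallelogram law gives $\sum_SM_S^*M_S=1$. Summing over $S$, we obtain $(\rank P)^2\geq2^m/4$.
\end{proof}

We now suppose that the conclusion of Lemma \ref{symmetry} fails, and we construct unitaries which contradict Lemma \ref{dimension}.

\subsubsection{Choice of an energy}
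Write $\bar\la_r=\E\la_r(\cH)$ and $w=x/(4m)$. The numbers $\bar\la_{2^l}$, $0\leq l\leq m/2-1$, cut the interval $[\bar\la_1,\bar\la_1+x/2]$ into at most $m/2$ pieces, and the last of these numbers lies to the right of it. So there are non-random $E$ and $r$, with $2r\leq2^{m/2-1}$, such that
$$[E-w,E+3w]\subseteq[\bar\la_r,\bar\la_{2r}]\cap[\bar\la_1,\bar\la_1+x/2].$$
Let $P=\mathbf 1(\cH\leq E+2w)$. Take the set of measure at least $3/4$ given by the assumption. Intersect it with the event in \eqref{norms} and with the event that $\la_1,\la_r,\la_{2r}$ are within $\varrho\log n$ of their means. The resulting set $\Omega_0$ has measure at least $1/2$. Let $\Omega_1$ be its $(\log n)$-neighborhood. By \eqref{lip} and \eqref{small}, on $\Omega_1$ we have $E+2w\leq\la_1(\cH)+x$ and, for all $i\in U$,
\begin{equation}\label{good}
\la_r(\cH)\leq E,\qquad\rank P<2r,\qquad\|\Phi_i(P)\|_2\leq\vartheta\sqrt{2r},\qquad\|H_i\|\leq C .
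\end{equation}

\subsubsection{A torus of couplings}
For each $S$ with $|S|=q$, let $g_S$ be an independent standard Gaussian vector in $\bigotimes_{i\in S\cap U}\mathbb R^2$. For $\theta\in\mathbb R^U$ define
$$J_S(\theta)=\Big\langle g_S,\ \bigotimes_{i\in S\cap U}(\cos\theta_i,\sin\theta_i)\Big\rangle .$$
Let $\cH(\theta)=H(J(\theta))+R$ and $V_i=\partial_i\cH$, where $\partial_i=\partial/\partial\theta_i$. If $\mathbf e_i$ are the coordinate vectors, then
\begin{equation}\label{equiv}
\cH(\theta+\pi\mathbf e_i)=W_i\cH(\theta)W_i^*,\qquad V_i(\theta)=H_i\big(J(\theta+\tfrac\pi2\mathbf e_i)\big).
\end{equation}
For each fixed $\theta$, the variables $J_S(\theta)$ and $\partial_iJ_S(\theta)$, $i\in S\cap U$, are independent standard Gaussians, because they are the components of $g_S$ along orthonormal vectors.

Let $\Theta$ be the set of $\theta$ with at most two nonzero coordinates, and let $\Omega_2$ be the event that $J(\theta)\in\Omega_1$ for all $\theta\in\Theta$. We claim that $\PP(\Omega_2)\geq1/2$. Modulo $2\pi$, the set $\Theta$ is a union of at most $n^2$ two-dimensional tori. With probability tending to one, the map $\theta\mapsto J(\theta)$ is $n^q$-Lipschitz on each of them. At any given $\theta$, Gaussian isoperimetry \cite{BLM} shows that $J(\theta)$ is within $\log n-1$ of $\Omega_0$, except with probability at most $e^{-(\log n-1)^2/2}$. A union bound over $n^{-q}$-nets of the tori proves the claim.

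We write $V(s)=e^{\ii s\cH}Ve^{-\ii s\cH}$, with all matrices evaluated at the same $\theta$. Fix $\theta$ and condition on $J(\theta)\in\Omega_1$. For $i\neq j$, the matrices $V_i$ and $V_j$ are conditionally independent, and the conditional mean of $V_iPV_i$ is $q\Phi_i(P)$. Moreover,
$$\|PV_iP\|_2^2=\langle P,V_iPV_i\rangle,\qquad\|PV_i(s)V_j(s')P\|_2^2=\big\langle(V_iPV_i)(s),(V_jPV_j)(s')\big\rangle .$$
Let $\E'$ denote the expectation restricted to $\Omega_2$, i.e., $\E'Z=\E[\mathbf 1_{\Omega_2}Z]$. For $\theta\in\Theta$ we have $\Omega_2\subseteq\{J(\theta)\in\Omega_1\}$. So \eqref{good} gives, for all real $s,s'$,
\begin{equation}\label{VV}
\E'\|PV_iP\|_2^2\leq C\vartheta r,\qquad\E'\|PV_i(s)V_j(s')P\|_2^2\leq C\vartheta^2r .
\end{equation}

\subsubsection{Quasi-adiabatic transport}
Let $\chi$ be a smooth even function supported in $(-1,1)$, with $0\leq\chi\leq1$ and $\chi=1$ near $0$. Let $\check\chi$ be the Schwartz function with $\int\check\chi(s)e^{\ii st}ds=\chi(t)$. The function $\varphi=\frac12(\operatorname{sgn}-\operatorname{sgn}*\check\chi)$ is real, bounded and rapidly decreasing, and $\int\varphi(s)e^{\ii st}ds=\ii(1-\chi(t))/t$. We define the Hermitian matrices
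$$A_i(\theta)=\int_{\mathbb R}\varphi(ws)V_i(s)\,ds .$$
The \emph{transport} along a path $\theta(t)$ is the unitary solution of $\dot Z=\ii\sum_i\dot\theta_iA_iZ$ which starts from the identity.

Let $f$ be smooth, with $0\leq f\leq1$, $|f'|\leq2/w$, $f=1$ on $(-\infty,E]$ and $f=0$ on $[E+w,\infty)$. Put $p(\theta)=f(\cH(\theta))$. Then $p=PpP$, and on $\Omega_2$ we have $r\leq\|p(\theta)\|_2^2\leq2r$ for $\theta\in\Theta$. In an eigenbasis of $\cH(\theta)$,
$$\big(\partial_ip-\ii[A_i,p]\big)_{\mu\nu}=\chi\Big(\frac{\la_\mu-\la_\nu}w\Big)\frac{f(\la_\mu)-f(\la_\nu)}{\la_\mu-\la_\nu}\,(V_i)_{\mu\nu},$$
where the quotient means $f'(\la_\mu)$ if $\la_\mu=\la_\nu$. This entry vanishes unless $\la_\mu,\la_\nu\leq E+2w$. Hence $\|\partial_ip-\ii[A_i,p]\|_2\leq2w^{-1}\|PV_iP\|_2$.

Let $Z$ be the transport along a non-random path in $\Theta$ from $0$ to $\theta$, made of segments parallel to the axes and of length at most $4\pi$. Differentiating $Z^*pZ$ along the path and using \eqref{VV}, we get
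\begin{equation}\label{parallel}
\E'\|Zp(0)-p(\theta)Z\|_2^2\leq C\vartheta rw^{-2}.
\end{equation}

The curvature is $\cF_{ij}=\partial_iA_j-\partial_jA_i-\ii[A_i,A_j]$, $i\neq j$. By Duhamel's formula,
$$\partial_j\big(V_i(s)\big)=(\partial_j\partial_i\cH)(s)+\ii\int_0^s[V_j(s'),V_i(s)]\,ds' .$$
The second derivatives of $\cH$ cancel in $\cF_{ij}$. So $\cF_{ij}$ is an integral of the commutators $[V_i(s),V_j(s')]$ against a non-random measure of total variation at most $Cw^{-2}$. For $\theta$ in the $(\theta_i,\theta_j)$-plane, \eqref{good}, \eqref{equiv} and \eqref{VV} give
\begin{equation}\label{curv}
\|\cF_{ij}\|\leq Cw^{-2}\ \text{ on }\Omega_2,\qquad\E'\|p\cF_{ij}p\|_1\leq\sqrt{2r}\,\E'\|P\cF_{ij}P\|_2\leq C\vartheta rw^{-2}.
\end{equation}

\subsubsection{Almost anticommuting unitaries}
Let $Z_i$ be the transport along the segment from $0$ to $\pi\mathbf e_i$. Put $\Gamma_i=W_i^*Z_i$ and $p_0=p(0)$. Since $p(\pi\mathbf e_i)=W_ip_0W_i^*$, the bound \eqref{parallel} gives
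\begin{equation}\label{comm}
\E'\|[\Gamma_i,p_0]\|_2^2\leq C\vartheta rw^{-2}.
\end{equation}

Fix $i\neq j$. In the $(\theta_i,\theta_j)$-plane, let $Z(t)$ be the transport along
$$(0,0)\to(0,t)\to(\pi,t)\to(\pi,\pi),\qquad0\leq t\leq\pi .$$
By \eqref{equiv}, translation by $\pi\mathbf e_i$ conjugates $A_j$ by $W_i$, and similarly with $i$ and $j$ exchanged. Hence
$$Z(0)=W_iZ_jW_i^*Z_i=W_iW_j\Gamma_j\Gamma_i,\qquad Z(\pi)=W_jW_i\Gamma_i\Gamma_j=-W_iW_j\Gamma_i\Gamma_j .$$
It follows that
\begin{equation}\label{hol}
\|\{\Gamma_i,\Gamma_j\}p_0\|_2^2=\|(Z(0)-Z(\pi))p_0\|_2^2=2\operatorname{Re}\big\langle Z(0)p_0,(Z(0)-Z(\pi))p_0\big\rangle .
\end{equation}

Split the path of $Z(t)$ at the point $\theta=(s,t)$, and write $Z(t)=Z_+Z_-$, where $Z_-$ is the transport up to $\theta$. The matrix $(\partial_t-\ii A_j)Z_-$ vanishes at $s=0$, and applying $\partial_s-\ii A_i$ to it gives $-\ii\cF_{ij}Z_-$. Solving this equation in $s$, we obtain
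$$\frac d{dt}Z(t)=-\ii\int_0^\pi Z_+\cF_{ij}(s,t)Z_-\,ds .$$
Both $Z_-$ and $\tilde Z=Z_+^*Z(0)$ are transports from $0$ to $\theta$ to which \eqref{parallel} applies. By \eqref{hol},
$$\|\{\Gamma_i,\Gamma_j\}p_0\|_2^2\leq2\int_0^\pi\!\!\int_0^\pi\big|\langle\tilde Zp_0,\cF_{ij}Z_-p_0\rangle\big|\,ds\,dt .$$
We replace $Z_-p_0$ by $p(\theta)Z_-$ and $\tilde Zp_0$ by $p(\theta)\tilde Z$. On $\Omega_2$, the integrand is then bounded by
$$\|p\cF_{ij}p\|_1+\sqrt{2r}\,\|\cF_{ij}\|\big(\|Z_-p_0-pZ_-\|_2+\|\tilde Zp_0-p\tilde Z\|_2\big).$$
Now \eqref{parallel} and \eqref{curv} give
\begin{equation}\label{anti}
\E'\|\{\Gamma_i,\Gamma_j\}p_0\|_2^2\leq C\sqrt\vartheta\,rw^{-3}.
\end{equation}

We sum \eqref{comm} and \eqref{anti} over $i$ and $j$. Since $\PP(\Omega_2)\geq1/2$, there is a realization in $\Omega_2$ for which $\xi=p_0/\|p_0\|_2$ satisfies the two bounds of Lemma \ref{dimension} with
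$$\delta^2\leq Cm^2\sqrt\vartheta\,w^{-3}\leq Cm^5\sqrt\vartheta\,x^{-3}\leq Cc_0m^{-6}.$$
Here $C$ depends only on $q$. If $c_0$ is small enough, Lemma \ref{dimension} gives $\rank P\geq2^{m/2-1}$ at $\theta=0$. This contradicts $\rank P<2r\leq2^{m/2-1}$ and completes the proof of Lemma \ref{symmetry}.\qed

\end{document}
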